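# Sharpness of the Phase Transition under Finite-Range Dependence: An Approach Based on Counting Contacts

Claude

*Autonomous unpublished manuscript*

**Abstract.** In independent percolation, cluster sizes have exponential tails throughout the subcritical phase. Existing extensions to dependent models require either a monotonic measure or a construction of the model from independent variables. We show that a finite range of dependence is enough. On a quasi-transitive graph, every invariant finitely dependent percolation either has exponentially decaying cluster sizes or percolates after an arbitrarily sparse independent sprinkling. This follows from a finite-size criterion that holds on all graphs of bounded degree and needs no symmetry. The proof replaces the BK inequality by a double-counting bound on the number of places where an open path is forced to touch a cluster. We give applications to finite-energy families, random environments and Cox processes.

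## 1 Introduction

A percolation model has a sharp phase transition if cluster sizes decay exponentially at every parameter below the threshold for an infinite cluster. Menshikov (1986) and Aizenman and Barsky (1987) proved this for independent percolation. The simplest relaxation of independence is *finite dependence*, under which edge sets beyond a fixed distance from each other are independent. Such models arise from coarse-graining and from truncating long-range fields. At extreme densities they are controlled by product measures (Liggett, Schonmann and Stacey, 1997), but that comparison says nothing near the critical point. To our knowledge, it has remained open whether finite dependence suffices for sharpness, even on $\mathbb Z^d$ and even for models with finite energy.

The classical proofs use the BK inequality, which most dependent models do not satisfy; see Duminil-Copin (2017). The main alternative is the decision-tree inequality of O'Donnell, Saks, Schramm and Servedio (2005), known as OSSS. Duminil-Copin, Raoufi and Tassion (2019) extended it to monotonic measures, and Panagiotis and Veitch (2026) to random-cluster models with random couplings. Without monotonicity, it is applied to independent variables from which the model is built. Examples include noised finite-range Gaussian fields (Duminil-Copin, Goswami, Rodriguez and Severo, 2023) and constrained-degree percolation (Hartarsky and Silva, 2025). Alves, Amir, Baldasso and Teixeira (2021) single out the model-specific nature of such differential inequalities as an obstacle to a general theory.

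We prove subcritical sharpness for *all* invariant finitely dependent models, with the parameter entering through independent sprinkling (Theorem 3). The same conclusion follows for monotone families with a finite-energy property (Corollary 1). We assume no positive association and no representation by independent variables.

The difficulty is that finite dependence gives no control next to a cluster that has been explored. A path that continues a connection beyond that cluster may touch it many times, and the conditional law is unknown at each contact. Sprinkling repairs $m$ contacts at a cost exponential in $m$, so one must show that more than $m$ contacts are rarely needed. Opening one contact and counting preimages gives a bound of order $1/m$, which just fails to be summable over scales. Our main estimate improves this to $m^{-1-a}$ with $a>0$.

The closest results are those of Hirsch, Jahnel and Muirhead (2022), on Cox percolation in a finite-range environment, and of Henry and Mörters (2026), on edges whose probabilities depend on independent vertex types. Our setting is more general in two respects. First, their models are *block factors*, meaning finite-range functions of independent variables, and their proofs apply OSSS to those variables. A finitely dependent process need not be a block factor (Burton, Goulet and Meester, 1993; Holroyd and Liggett, 2016). Second, they work in Euclidean space, while our criterion holds on every graph of bounded degree. On the other hand, both papers obtain a linear lower bound on the percolation probability above the threshold. We obtain a lower bound that is uniform over models, but not a linear one.

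Section 2 describes the model. Section 3 states the contact inequality and the exploration behind it. Section 4 contains the main theorems, Section 5 their applications, and Section 6 the remaining questions. Complete proofs are in Appendix A. The only percolation result they take as given is Russo's formula for product measures.

## 2 Percolation under Finite-Range Dependence

### 2.1 Notation and setting

Let $G=(V,E)$ be a countable simple graph with maximum degree at most $\Delta$. A *percolation* is a random set $\omega\subseteq E$ of *open* edges. Its *clusters* are the components of $(V,\omega)$. Paths have no repeated vertices and may consist of one vertex. Fix an integer $k\ge1$.

**Assumption 1 (Finite-range dependence).** If every endpoint of an edge in $F\subseteq E$ is at distance at least $k$ from every endpoint of an edge in $F'\subseteq E$, then $\omega\cap F$ and $\omega\cap F'$ are independent.

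**Assumption 2 (Invariance).** The law of $\omega$ is invariant under a group of automorphisms of $G$ that has finitely many orbits on $V$.

### 2.2 The critical point: definition, motivation, and examples

Let $\eta_t$ contain each edge independently with probability $t$, independently of $\omega$. Put $\omega_t=\omega\cup\eta_t$, and let $C_t(x)$ be the cluster of $x$ in $\omega_t$. Define
$$t_c=\sup\{t\in[0,1]:\ \omega_t\text{ almost surely has no infinite cluster}\},\qquad \sup\emptyset=0 .$$

A general theorem needs some condition on how the parameter acts. Otherwise one could reparametrize independent percolation on $\mathbb Z^2$ so that it stays critical over an interval. Sprinkling provides such a condition without restricting $\omega$. Section 5 treats other parametrizations.

**Example 1 (independent percolation).** Taking $\omega=\emptyset$ gives Bernoulli percolation, with $t_c=p_c$.

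**Example 2 (block factors).** Give the vertices i.i.d. labels, and decide the state of each edge by an invariant rule from the labels within a bounded distance. The rule need not be monotone.

**Example 3 (beyond block factors).** Holroyd and Liggett (2016) construct stationary finitely dependent proper colorings of $\mathbb Z^d$, which cannot be block factors. Any translation-invariant local rule applied to such a coloring satisfies Assumptions 1 and 2.

### 2.3 A separation condition

It is convenient to work on an auxiliary graph $H$ on which the dependence has range one. For a vertex set $W$, let $\overline W$ consist of $W$ and its neighbors in $H$. An edge *meets* $W$ if it has an endpoint in $W$.

**Assumption 3 (Separation).** For every vertex set $W$, the states of the edges meeting $W$ are jointly independent of the states of the edges not meeting $\overline W$.

This property is preserved by sprinkling and by restriction to an induced subgraph.

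**Proposition 1 (Reduction to range one).** Let $\omega$ satisfy Assumption 1. Let $H$ join all distinct vertices at $G$-distance at most $k$, so that its degrees are at most $D=(\Delta+1)^k$. Then $\omega$, viewed as a percolation on $H$, satisfies Assumption 3. Moreover, for $\delta\in(0,1)$, sprinkling on $H$ with density $(\delta/(D+1)^2)^k$ can be coupled with sprinkling on $G$ with density $\delta$ so that the cluster of each $x$ in the first model is contained in $C_\delta(x)$.

## 3 The Contact Inequality

In this section and in Section 4.1, $H$ is a finite graph with vertex set $V$ and degrees at most $D$. We fix
$$\varepsilon\in(0,1/4],\qquad a=\varepsilon/8 .$$
For a configuration $\sigma$, write $\sigma[W]$ for the open subgraph induced on $W$.

Fix a set $S\subseteq V$, a root $x\in S$ and a set $\Gamma\subseteq V$ of *marked* vertices. Let $\partial S$ be the set of vertices of $S$ with a neighbor outside $S$. We use the following terms.

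- A *piece* is a component of $\sigma[S]$. The *root piece* $P$ is the one containing $x$.
- A *terminal* is a vertex of $\partial S\cup(\Gamma\cap S)$. The number of terminals in $P$ is $N$.
- A *contact* is a vertex of $\overline P\setminus P$. The set of contacts outside $S$ is $Z$, so $|Z|\le DN$.
- The *contact number* $\kappa$ is the least number of contacts on an open path from $Z$ to $\Gamma$ that avoids $P$. If there is no such path, $\kappa=\infty$.

If $x$ is connected to $\Gamma$ and $P\cap\Gamma=\emptyset$, then $\kappa<\infty$. To see this, take the part of a connecting path after its last visit to $P$.

**Proposition 2 (Contact inequality).** Suppose the edges of $\sigma$ are independent, each open with probability in $[\varepsilon,1]$. There is $A_0=A_0(D,\varepsilon)$ such that, for every integer $\ell\ge1$,
$$\mathbb P(6\ell\le\kappa<\infty)\le A_0\,\ell^{-1-a}\,\mathbb E N .$$

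The proposition concerns independent edges, and we apply it conditionally on $\omega$. Its proof opens closed edges at contacts and bounds the number of ways in which the resulting configuration could have arisen. When several contacts lie in one piece, opening them creates cycles, and it is no longer clear which edges were opened. The following exploration lets us recover them.

Given a set $B\subseteq S$ of *deleted* vertices, say that $v\in S\setminus B$ *splits* if two terminals other than $v$ are connected in $\sigma[S\setminus B]$ but not in $\sigma[S\setminus(B\cup\{v\})]$.

> **Algorithm 1 (Exploration with deletion).** Fix an order on the edges of $H$, and start with $R=B=\{x\}$.
>
> 1. **Examine** the first unexamined edge $uv$ with $u\in R$ and $v\in S\setminus R$. Stop if there is none.
> 2. **If $uv$ is open,** add $v$ to both $R$ and $B$.
> 3. **If $uv$ is closed,** add $v$ to $B$, unless $v$ is a terminal or $v$ splits.
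> 4. **Repeat.**

The algorithm ends with $R=P$. The next edge to be examined depends only on the states of the edges already examined.

**Remark 1 (Related arguments).** Counting preimages of a local modification is the usual multi-valued map principle. Our bounds on bridges in terms of terminals follow the trifurcation count of Burton and Keane (1989). Cluster repulsion inequalities (Pete, 2008; Hutchcroft, 2022) also bound how often clusters touch. Proposition 2 counts only the contacts that a path cannot avoid. Its bound is proportional to $\mathbb EN$ at the same edge probabilities, which is what the differential inequality below requires.

## 4 Finite-Size Criterion and Sharpness

### 4.1 Two inequalities under finite-range dependence

Let $\omega$ satisfy Assumption 3 on $H$, and take $\sigma=\omega_t$, with sprinkling on the edges of $H$. Following Aizenman and Barsky (1987), let $\Gamma$ contain each vertex independently with probability $1-\mathrm e^{-h}$, independently of everything else. Define
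$$M_x(t,h)=\mathbb P(x\leftrightarrow\Gamma)=\mathbb E\big[1-\mathrm e^{-h|C_t(x)|}\big],\qquad M(t,h)=\max_xM_x(t,h).$$
For $0<m<1$ put $\psi(m)=(\log(1/m))^{-1-a}$, an increasing function of $m$.

**Theorem 1.** There are constants $A_1$ and $A$, depending only on $D$ and $\varepsilon$, such that the following hold for $t\in[\varepsilon,1)$ and $h>0$. Omitted arguments are $(t,h)$.

(a) For every set $S$ containing $x$,
$$M_x\le\mathbb E\big[1-\mathrm e^{-h|P|}\big]+A_1\psi(M)\,\mathbb E\big[|P\cap\partial S|+h|P|\big].\tag{1}$$

(b) For every $x$,
$$\mathbb E\big[(1-\mathrm e^{-h|C_t(x)|})^2\big]=2M_x-M_x(t,2h)\le A\psi(M)\,(\partial_tM_x+M_x).\tag{2}$$

Part (a) substitutes for the inequalities of Hammersley (1957), Simon (1980) and Lieb (1980). Part (b) substitutes for the Aizenman–Barsky inequality. We pass from (a) to (b) by conditioning on the set of vertices connected to the target, as in Duminil-Copin and Tassion (2016).

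### 4.2 Sharpness

We now return to the graph $G$.

**Theorem 2 (Finite-size criterion).** For all $\Delta,k\ge1$ and $\delta\in(0,1)$ there is $c=c(\Delta,k,\delta)>0$ with the following property. Let $\omega$ satisfy Assumption 1, and suppose that for some integer $n$,
$$\sup_x\mathbb P(|C_\delta(x)|\ge n)\le c .$$
Then there is $b=b(\Delta,k,\delta,n)>0$ such that $\mathbb P(|C_0(x)|\ge m)\le3\mathrm e^{-bm}$ for all $x$ and $m$.

**Theorem 3 (Sharpness).** Let $\omega$ satisfy Assumptions 1 and 2.

(a) If $0\le t<t_c$, there is $b_t>0$ such that $\mathbb P(|C_t(x)|\ge m)\le3\mathrm e^{-b_tm}$ for all $x$ and $m$.

(b) If $t_c<t\le1$, then $\max_x\mathbb P(|C_t(x)|=\infty)\ge c\big(\Delta,k,(t-t_c)/2\big)$.

In particular, either the cluster sizes of $\omega$ have exponential tails, or $\omega_t$ has an infinite cluster with positive probability for every $t>0$.

### 4.3 Interpretation of the conditions

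The constant $c$ depends neither on the scale $n$ nor on the law of $\omega$. Invariance serves only to make the finiteness of clusters uniform in $x$. Neither amenability nor unimodularity is needed. Theorem 3 shows that the thresholds for exponential decay, for finite mean cluster size and for the absence of infinite clusters coincide.

For independent percolation, the BK inequality gives a factor of order $M$ where (1) and (2) have $\psi(M)$. The much weaker factor suffices because $\sum_{j\ge1}\psi(2^{-j})<\infty$. Roughly, each halving of $M$ uses an amount $\psi(M)$ of sprinkling, and the total must be small. This is why the exponent in Proposition 2 has to exceed one.

## 5 Application to Other Parametrizations

In the next statement, *finitely dependent* and *invariant* refer to the analogues of Assumptions 1 and 2.

**Corollary 1.**

(a) *Finite-energy families.* Let $(\xi_e)_{e\in E}$ be invariant, finitely dependent labels in $(-\infty,\infty]$, and put $\omega^s=\{e:\xi_e\le s\}$. Let $\mathcal F_e$ be generated by the labels other than $\xi_e$. Suppose that $s<s'$ and that, for some $\delta>0$ and every $e$,
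$$\mathbb P(s<\xi_e\le s'\mid\mathcal F_e)\ge\delta\,\mathbb P(\xi_e>s\mid\mathcal F_e)\quad\text{almost surely}.\tag{3}$$
If $\omega^{s'}$ almost surely has no infinite cluster, then the cluster sizes of $\omega^s$ have exponential tails.

(b) *Site percolation.* An invariant, finitely dependent site percolation either has exponential tails for its cluster sizes, or percolates with positive probability after every independent sprinkling of sites with positive density.

(c) *Cox percolation.* Let $\Lambda$ be a $\mathbb Z^d$-stationary, locally finite random measure on $\mathbb R^d$ with finite range of dependence. Suppose it dominates a fixed positive multiple of Lebesgue measure. Join points of a Cox process with intensity $\lambda\Lambda$ when their distance is less than one. For every $\lambda$ below the percolation threshold, the largest diameter of a component meeting the unit cube has an exponential tail.

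**Example 4 (Bernoulli percolation on a random subgraph).** Let $\omega$ satisfy Assumptions 1 and 2. Suppose each edge is open with conditional probability at least some $c_0>0$ given all other edges. Give the open edges independent uniform labels in $[0,1]$, and the closed edges the label $\infty$. Then (3) holds with $\delta=c_0(s'-s)$ for $0\le s<s'\le1$. So Bernoulli percolation on $\omega$ has exponential decay throughout its subcritical phase.

**Example 5 (random couplings).** Let $(J_e)$ be invariant and finitely dependent, with $J_e\ge c_0>0$. Given $J$, open the edges independently with probabilities $1-\mathrm e^{-sJ_e}$. Exponential labels with rates $J_e$ satisfy (3) with $\delta=1-\mathrm e^{-c_0(s'-s)}$ for $0\le s<s'$.

## 6 Discussion

Finite dependence and a small amount of independent noise are enough for subcritical sharpness. The proof uses the dependence assumption only to decouple an explored set from the edges away from it. The remaining work is a combinatorial estimate for the noise, valid for every realization of $\omega$.

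Two questions are not settled here. The first is whether the bound in Theorem 3(b) can be made linear in $t-t_c$. Some authors include that bound in the definition of sharpness, and the logarithmic factor in (2) is too weak to give it. The second is whether the lower bound on conditional probabilities in Example 4 can be dropped. Our argument opens edges at contacts, so it does not apply when some of those edges can never be opened.

## References

- Aizenman, M. and Barsky, D. J. (1987). Sharpness of the phase transition in percolation models. *Comm. Math. Phys.* 108.
- Alves, C., Amir, G., Baldasso, R. and Teixeira, A. (2021). Percolation phase transition on planar spin systems. arXiv:2105.13314.
- Burton, R. M., Goulet, M. and Meester, R. (1993). On 1-dependent processes and $k$-block factors. *Ann. Probab.* 21.
- Burton, R. M. and Keane, M. (1989). Density and uniqueness in percolation. *Comm. Math. Phys.* 121.
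- Duminil-Copin, H. (2017). Sixty years of percolation. arXiv:1712.04651.
- Duminil-Copin, H., Goswami, S., Rodriguez, P.-F. and Severo, F. (2023). Equality of critical parameters for percolation of Gaussian free field level sets. *Duke Math. J.* 172.
- Duminil-Copin, H., Raoufi, A. and Tassion, V. (2019). Sharp phase transition for random-cluster and Potts models via decision trees. *Ann. of Math.* 189.
- Duminil-Copin, H. and Tassion, V. (2016). A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. *Comm. Math. Phys.* 343.
- Hammersley, J. M. (1957). Percolation processes: lower bounds for the critical probability. *Ann. Math. Statist.* 28.
- Hartarsky, I. and Silva, R. W. C. (2025). Sharpness of the phase transition for constrained-degree percolation. arXiv:2509.16162.
- Henry, O. and Mörters, P. (2026). Sharp phase transition for percolation with short-range dependencies. arXiv:2607.14993.
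- Hirsch, C., Jahnel, B. and Muirhead, S. (2022). Sharp phase transition for Cox percolation. arXiv:2203.01251.
- Holroyd, A. E. and Liggett, T. M. (2016). Finitely dependent coloring. *Forum Math. Pi* 4.
- Hutchcroft, T. (2022). Transience and anchored isoperimetric dimension of supercritical percolation clusters. arXiv:2207.05226.
- Lieb, E. H. (1980). A refinement of Simon's correlation inequality. *Comm. Math. Phys.* 77.
- Liggett, T. M., Schonmann, R. H. and Stacey, A. M. (1997). Domination by product measures. *Ann. Probab.* 25.
- Menshikov, M. V. (1986). Coincidence of critical points in percolation problems. *Soviet Math. Dokl.* 33.
- O'Donnell, R., Saks, M., Schramm, O. and Servedio, R. (2005). Every decision tree has an influential variable. *Proc. 46th FOCS*.
- Panagiotis, C. and Veitch, W. (2026). Subcritical sharpness for real-valued spin models. arXiv:2605.31344.
- Pete, G. (2008). A note on percolation on $\mathbb Z^d$: isoperimetric profile via exponential cluster repulsion. *Electron. Commun. Probab.* 13.
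- Simon, B. (1980). Correlation inequalities and the decay of correlations in ferromagnets. *Comm. Math. Phys.* 77.
- Vuillemin, J. (1980). A unifying look at data structures. *Comm. ACM* 23.

## Appendix A: Supplement for Theoretical Results

### A.1 Proof of the Reduction (Proposition 1)

**Lemma 1.** Let $(I_f)$ be a countable family of subsets of a countable set $I$. Suppose each has size at most $k$, and each element of $I$ lies in at most $J$ of them. Then an i.i.d. subset $X\subseteq I$ of density $\delta$ can be coupled with an i.i.d. set of indices of density $(\delta/J)^k$ so that $I_f\subseteq X$ for every selected index $f$.

*Proof.* Toss an independent coin with success probability $\delta/J$ for each pair $(i,f)$ with $i\in I_f$. Select $f$ if all its coins succeed, and put $i$ in $X$ if at least one of its coins succeeds. The indices are selected independently, with probabilities at least $(\delta/J)^k$. The elements enter $X$ independently, with probabilities at most $\delta$. Thin the first set and enlarge the second to obtain the exact densities. ∎

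An edge of $G$ meeting $W$ has both ends within $G$-distance $1$ of $W$. An edge of $G$ not meeting $\overline W$ has both ends at $G$-distance at least $k+1$ from $W$. Edges of $H$ outside $E$ are never in $\omega$. Hence Assumption 1 implies Assumption 3.

For each edge $f$ of $H$, let $I_f$ be the edge set of a shortest path in $G$ between its ends. If $I_f$ contains an edge at $u$, both ends of $f$ lie in $\overline{\{u\}}$. So Lemma 1 applies with $J=(D+1)^2$ and gives the coupling. ∎

### A.2 Proof of the Contact Inequality (Proposition 2)

Call a piece $Q\ne P$ *long* if it has two terminals, possibly equal, that are not joined by any path in $\sigma[Q]$ with at most $\ell$ contacts. Sections A.2.1 and A.2.2 prepare two counting estimates. Section A.2.3 uses them to bound the probability that a long piece exists. Section A.2.4 treats the case in which no piece is long.

#### A.2.1 Opening edges and counting bridges

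If $F$ is a set of $j$ closed edges of $\sigma$, then $\mathbb P(\sigma)\le\varepsilon^{-j}\mathbb P(\sigma\cup F)$. Suppose that each $\sigma$ is assigned a family $\mathcal A(\sigma)$ of such $j$-sets, and that each $\sigma'$ has at most $\beta(\sigma')$ representations as $\sigma\cup F$ with $F\in\mathcal A(\sigma)$. Summing over pairs $(\sigma,F)$ gives
$$\mathbb E|\mathcal A|\le\varepsilon^{-j}\,\mathbb E\beta.\tag{4}$$

A *bridge* is an edge $e$ of $\sigma[P]$ whose removal disconnects $\sigma[P]$. Let $Q_e$ be the side not containing $x$. The endpoint of $e$ in $Q_e$ is its *head*, and the other endpoint is its *tail*.

Given a family $\mathcal B$ of bridges and $e\in\mathcal B$, let $X_e$ be the component of the head of $e$ in $\sigma[P]-\mathcal B$. These sets are disjoint. The *children* of $e$ are the members of $\mathcal B$ with tail in $X_e$. If $e$ has no child, then $Q_e=X_e$. If its only child is $e'$, then $Q_e=X_e\sqcup Q_{e'}$. A rooted forest has at least as many leaves as vertices with two or more children. Hence
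$$\text{at least half of the members of }\mathcal B\text{ have at most one child.}\tag{5}$$

Say that $v$ is *$n$-balanced in* $Q$ if $\sigma[Q]$ has two edge-disjoint connected subgraphs, each containing $v$ and at least $n$ terminals. The subgraphs may share vertices and may be single vertices. A contact in $S$ is *$n$-balanced* if it is $n$-balanced in its piece.

**Lemma 2.** The expected number of $n$-balanced contacts is at most $2\,\mathbb EN/(\varepsilon n)$.

*Proof.* In any configuration, let $\mathcal B$ consist of the bridges $e$ whose head is $n$-balanced in $Q_e$. If $e\in\mathcal B$ has at most one child, one of its two subgraphs uses no child and therefore lies in $X_e$. So $X_e$ contains at least $n$ terminals, and (5) gives $|\mathcal B|\le2N/n$.

For each $n$-balanced contact $v$, choose an edge from $P$ to $v$. This edge is closed, and opening it makes it a member of $\mathcal B$ in the new configuration. Apply (4) with $j=1$. ∎

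#### A.2.2 Chains of contacts

Run Algorithm 1, calling each examination of an edge a *step*. For a contact $v\in S$, let $\tau(v)$ be the first step that examines an edge leading to $v$, and let $e_v$ be that edge.

Let $Q\neq P$ be a piece that contains a terminal. All examined edges leading to $Q$ are closed. So no terminal of $Q$ is deleted, and the terminals of $Q$ remain connected in $\sigma[Q\setminus B]$ throughout. Choose, by a fixed rule, a minimal subtree $T$ of the final graph $\sigma[Q\setminus B]$ that contains all terminals of $Q$.

If a vertex of $Q$ splits at some time, it lies on every path that joins a certain pair of terminals from then on. It therefore lies on $T$ and splits at all later times.

The *nodes* of $T$ are its terminals and its vertices of degree at least three. All other vertices of $T$ have degree two. The *segments* of $T$ are the paths left when the nodes are removed. A contact $v$ on a segment is not a terminal and is never deleted, so it splits at step $\tau(v)$. Consequently, just before step $\tau(v)$ and at all later times,
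$$\text{the two components of }T-v\text{ lie in different components of }\sigma[Q\setminus(B\cup\{v\})].\tag{6}$$

A *chain* of length $j$ is a sequence $(v_1,\dots,v_j)$ of distinct contacts that appear in this order along one segment, in either direction, with the following property. For each $i$, the vertex $v_i$ has the smallest value of $\tau$ among all contacts on the subpath from $v_i$ to $v_j$. In particular $\tau(v_1)<\dots<\tau(v_j)$, and every subsequence ending in $v_j$ is again a chain.

**Lemma 3.** The expected number of chains of length $j$, over all pieces, is at most $\varepsilon^{-j}\,\mathbb EN$.

*Proof.* Call a step *splitting* if the examined edge $uv$ is open and $v$ splits just before the step. A configuration has at most $N$ splitting steps. Indeed, partition the terminals of $P$ by connectivity in $\sigma[S\setminus B]$, with deleted terminals as singletons. This partition only becomes finer, and it does so strictly at each splitting step.

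Given a chain in a piece $Q$, put $\tau_i=\tau(v_i)$ and $\sigma'=\sigma\cup\{e_{v_1},\dots,e_{v_j}\}$. We show that $\tau_1$ is a splitting step of $\sigma'$, and that $(\sigma',\tau_1,j)$ determines $\sigma$ and the chain. The lemma then follows from (4) with $\beta=N$. We repeatedly use the fact that a path in $\sigma'[S]$ can leave or enter $Q$ only at $v_1,\dots,v_j$.

*Claim 1. The runs on $\sigma$ and $\sigma'$ examine the same edges up to and including step $\tau_1$, and they have the same set $B\cap Q$ at all times before that step.*

No modified edge is examined before step $\tau_1$, which gives the first assertion. We prove the second by induction. Write $B'$ for the deleted set in the run on $\sigma'$; it may differ from $B$ on $P$. Consider a step before $\tau_1$ whose edge leads to a non-terminal $w\in Q\setminus B$. That edge is closed in both configurations, so we must show that $w$ splits in both or in neither.

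Suppose $w$ does not split in $\sigma$. Then it is deleted, so $w\notin T$. Consider a terminal connected to $w$ in $\sigma'[S\setminus B']$. If it lies in $Q$, it lies on $T$. Otherwise a path from $w$ to it leaves $Q$ for the last time at some $v_i\in T$. In both cases the terminal is connected to $T$ while avoiding $B'\cup\{w\}$. Since $T$ also avoids this set, $w$ does not split in $\sigma'$.

Suppose $w$ splits in $\sigma$. It is a contact with $\tau(w)<\tau_1$, so it is not on the subpath of $T$ from $v_1$ to $v_j$. Hence all the $v_i$ lie in one component of $\sigma[Q\setminus(B\cup\{w\})]$. The new edges therefore cannot connect different components of that graph, and $w$ splits in $\sigma'$.

*Claim 2. Step $\tau_1$ is a splitting step of $\sigma'$.*

Its edge $e_{v_1}$ is open. The vertices $v_2,\dots,v_j$ lie in one component of $T-v_1$. By (6) and Claim 1, $v_1$ still separates the terminals on its two sides in $\sigma'$.

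*Claim 3. The triple $(\sigma',\tau_1,j)$ determines $\sigma$ and the chain.*

The run on $\sigma'$ identifies $e_{v_1}$ and $v_1$, and hence $\sigma''=\sigma'\setminus\{e_{v_1}\}$. This settles $j=1$. For $j\ge2$, we show that $\tau_2$ is the first step after $\tau_1$, in the run on $\sigma''$, at the end of which $v_1$ does not split.

Apply Claim 1 to the chain $(v_2,\dots,v_j)$. The runs on $\sigma$ and $\sigma''$ have the same set $B\cap Q$ before step $\tau_2$. As in Claim 2, $v_1$ splits in $\sigma''$ from step $\tau_1$ until just before step $\tau_2$.

Step $\tau_2$ finds $e_{v_2}$ open and deletes $v_2$. By (6) for $v_2$, the component of $v_1$ in what remains of $\sigma[Q]$ now meets $T$ in just one component of $T-v_2$. It contains none of $v_2,\dots,v_j$, so it is also the component of $v_1$ in what remains of $\sigma''[S]$. There is no node between $v_1$ and $v_2$. Hence all terminals of this component lie in the component of $T-v_1$ that does not contain $v_2$. They are connected without $v_1$, so $v_1$ no longer splits.

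We have recovered $(\sigma'',\tau_2,j-1)$, and induction on $j$ completes the proof. ∎

#### A.2.3 Bounding the probability of a long piece

**Lemma 4.** For $\ell\ge64$, the probability that some piece is long is at most $12\,\varepsilon^{-1}\ell^{-1-a}\,\mathbb EN$.

*Proof.* Let $q=\lfloor\log_{16}(\ell/4)\rfloor\ge1$ and $n=4^q$. Call a contact *deep* if it is the last vertex of a chain of length $q+1$.

A deep contact is the last vertex of at least $\binom qi$ chains of length $i+1$. For $i=\lfloor\varepsilon q/\mathrm e\rfloor$ we have $\binom qi\ge(\mathrm e/\varepsilon)^i$. By Lemma 3, the expected number of deep contacts is at most $\varepsilon^{-1}\mathrm e^{-i}\,\mathbb EN$. Combine this with Lemma 2, using $q\ge\log_{16}(\ell/64)$ and $\mathrm e\log16<8$. The expected number of contacts that are deep or $n$-balanced is at most
$$\varepsilon^{-1}\big(\mathrm e^{1-\varepsilon q/\mathrm e}+2\cdot4^{-q}\big)\mathbb EN\le\varepsilon^{-1}(\mathrm e+2)(64/\ell)^a\,\mathbb EN\le6\,\varepsilon^{-1}\ell^{-a}\,\mathbb EN.\tag{7}$$

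Next, each segment has fewer than $4^q$ contacts that are not deep. To see this, arrange its contacts in their Cartesian tree (Vuillemin, 1980). The root is the contact with least $\tau$, and the two subtrees are built recursively from the contacts on either side of it. The ancestors of $v$ that lie on one side of $v$, followed by $v$, form a chain. So a contact that is not deep has at most $2q-2$ ancestors. A binary tree has fewer than $4^q$ such vertices.

Now suppose $Q$ is long. Then some path in $T$ between terminals has more than $\ell$ contacts. Each node on this path is a terminal or starts a side branch containing a terminal, and these terminals are distinct. So a contact on the path with at least $n$ nodes strictly on each side is $n$-balanced. The remaining contacts of the path lie among at most $2n$ nodes and $2n-2$ segments. Of these, at most
$$2n+(2n-2)4^q\le2\cdot16^q\le\ell/2$$
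are not deep. Hence more than $\ell/2$ contacts are deep or $n$-balanced. Markov's inequality and (7) finish the proof. ∎

#### A.2.4 Bounding the contact number when no piece is long

Call a bridge $e$ *remote* if it has the following two properties.

- **(R1)** Every open path from $P\setminus Q_e$ to $Q_e$ whose interior is nonempty and avoids $P$ has more than $2\ell$ contacts.
- **(R2)** Some open path passes through the head of $e$, avoids $P\setminus Q_e$, and has both ends in $(V\setminus S)\cup\Gamma$. It has at least $\ell$ contacts before its first visit to $Q_e$, and at least $\ell$ after its last visit.

**Lemma 5.** The expected number of remote bridges is at most $2(D+2/\varepsilon)\,\ell^{-1}\,\mathbb EN$.

*Proof.* Let $\mathcal B$ be the family of remote bridges, and let $e\in\mathcal B$ have at most one child. Cut the path in (R2) at the head of $e$. One of the two halves uses no child of $e$. Follow that half from the head, and let $w$ be its last vertex in $X_e$. The *arm* of $e$ is the portion after $w$, stopped just before the next vertex of $P$ if there is one.

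The arm has at least $\ell$ contacts. If there is no later vertex of $P$, then $w$ is the last visit of this half to $Q_e$, and (R2) applies. Otherwise that vertex lies in $Q_{e'}$, where $e'$ is the child of $e$. The arm is then nonempty, because $e'$ is the only open edge from $X_e$ to $Q_{e'}$, and (R1) for $e'$ applies.

Every contact on the arm lies in $Z$ or is $1$-balanced. Indeed, no open edge joins $P$ to $S\setminus P$. So each end of a maximal subpath of the arm inside $S$ either has a neighbor outside $S$ or is a marked end of the path in (R2). Both ends are therefore terminals, and cutting the subpath at a contact gives the two required subgraphs.

Suppose the arms of distinct bridges $e_1$ and $e_2$ share a vertex that is among the first $\ell$ contacts of each. Their union then contains a path from $X_{e_1}$ to $X_{e_2}$ with at most $2\ell$ contacts, whose interior is nonempty and avoids $P$. One of $e_1,e_2$ separates $X_{e_1}$ from $X_{e_2}$ in $\sigma[P]$, so this contradicts (R1).

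By (5), $\ell|\mathcal B|/2$ is therefore at most $|Z|$ plus the number of $1$-balanced contacts. Now use $|Z|\le DN$ and Lemma 2. ∎

**Lemma 6.** Let $\mathcal E$ be the event that $6\ell\le\kappa<\infty$ and no piece is long. Then
$$\mathbb P(\mathcal E)\le2\varepsilon^{-1}(D+2/\varepsilon)\,\ell^{-2}\,\mathbb EN .$$

*Proof.* On $\mathcal E$, take a path $\gamma$ attaining $\kappa$, with contacts $c_1,\dots,c_\kappa$ in order. By minimality, only $c_1$ lies in $Z$. Fix $i$ with $3\ell<i\le4\ell$. Let $Q$ be the piece of $c_i$, and let $e$ be an edge from $P$ to $c_i$. In $\sigma\cup\{e\}$ the root piece is $P\cup Q$, and $e$ is a bridge with $Q_e=Q$. Every old contact outside $Q$ is still a contact. We show that $e$ is remote, counting only old contacts.

Let $y$ and $y'$ be the first and last vertices of $\gamma$ in $Q$. Both are terminals. Since $Q$ is not long and $\gamma$ is minimal, the part of $\gamma$ from $y$ to $y'$ has at most $\ell$ contacts. So there are at least $i-\ell\ge\ell$ contacts before $y$, and at least $\kappa-i-\ell\ge\ell$ after $y'$. This proves (R2).

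For (R1), take an open path from $P$ to $Q$ whose interior is nonempty and avoids $P\cup Q$. Its first interior vertex lies in $Z$, and its last vertex is a terminal of $Q$. Continue inside $Q$ to $y'$ using at most $\ell$ contacts. Then follow $\gamma$, using at most $\kappa-i$ more. By the definition of $\kappa$, the interior of the original path has at least $i-\ell>2\ell$ contacts. This proves (R1).

Each configuration in $\mathcal E$ thus has $\ell$ distinct closed edges, each of which becomes a remote bridge when it alone is opened. Apply (4) with $j=1$ and then Lemma 5. ∎

For $\ell\ge64$, Proposition 2 follows by adding the bounds of Lemmas 4 and 6. For $\ell<64$ it follows, after enlarging $A_0$, from
$$\mathbb P(\kappa<\infty)\le\mathbb P(Z\ne\emptyset)\le\mathbb EN.\tag{8}$$
∎

### A.3 Proof of the Two Inequalities (Theorem 1)

#### A.3.1 Proof of part (a)

By the observation before Proposition 2,
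$$M_x\le\mathbb E\big[1-\mathrm e^{-h|P|}\big]+\mathbb P(\kappa<\infty).$$
Also $\mathbb EN\le\mathbb E[|P\cap\partial S|+h|P|]$. It therefore suffices to show that $\mathbb P(\kappa<\infty)\le A_1\psi(M)\,\mathbb EN$.

We first treat paths with few contacts. Fix an integer $m$, a possible value $W$ of $P$, and $z\in\overline W\setminus S$. Let $\mathcal D_{W,z}$ be the event that some path of $H$ from $z$ to $\Gamma$ has at most $m$ vertices in $\overline W$, and that all its edges not meeting $\overline W$ are open. This event depends only on $\Gamma$ and the edges not meeting $\overline W$. The event $\{P=W\}$ depends only on the edges meeting $W$. By Assumption 3, the two events are independent.

On $\mathcal D_{W,z}$, choose such a path as a function of $\Gamma$ and the edges not meeting $\overline W$. It has at most $2m$ other edges. Conditionally on that information, they all lie in $\eta_t$ with probability at least $\varepsilon^{2m}$, and in that case $z\leftrightarrow\Gamma$. Hence $\mathbb P(\mathcal D_{W,z})\le\varepsilon^{-2m}M$. It follows that
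$$\mathbb P(\kappa\le m)\le\sum_W\mathbb P(P=W)\sum_{z\in\overline W\setminus S}\mathbb P(\mathcal D_{W,z})\le D\,\varepsilon^{-2m}M\,\mathbb EN .$$

Given $\omega$ and $\Gamma$, the edges of $\sigma$ are independent and open with probabilities $t$ or $1$. Apply Proposition 2 conditionally and average. For every $\ell\ge1$ we obtain
$$\mathbb P(\kappa<\infty)\le\big(D\,\varepsilon^{-12\ell}M+A_0\ell^{-1-a}\big)\mathbb EN .$$
Take
$$\ell=\Big\lfloor\frac{\log(1/M)}{24\log(1/\varepsilon)}\Big\rfloor .$$
If $\ell\ge1$, the first term in the bracket is at most $DM^{1/2}$, and both terms are bounded by constant multiples of $\psi(M)$. If $\ell=0$, then $\psi(M)$ is bounded below in terms of $\varepsilon$, and (8) suffices. ∎

#### A.3.2 Proof of part (b)

The equality in (2) follows by expanding the square. Let $K$ be the set of vertices connected to $\Gamma$, and write $C=C_t(x)$. The event $\{K=W\}$ depends only on $\Gamma$ and the edges meeting $W$. It is therefore independent of the configuration inside $V\setminus\overline W$.

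Apply (1) with $S=V\setminus\overline W$, multiply by $\mathbb P(K=W)$, and sum over all $W$ with $x\notin\overline W$. Put $S^*=V\setminus\overline K$, and let $P^*$ be the cluster of $x$ in $\sigma[S^*]$, with $P^*=\emptyset$ if $x\in\overline K$. By independence,
$$\mathbb P(x\notin\overline K)\,M_x\le\mathbb E\big[1-\mathrm e^{-h|P^*|}\big]+A_1\psi(M)\,\mathbb E\big[|P^*\cap\partial S^*|+h|P^*|\big].\tag{9}$$

We have $\mathbb P(x\in\overline K)\le(D+1)M$. Moreover $P^*\subseteq C$, and $P^*$ is empty unless $x\notin K$. Given $\sigma$, the event $x\notin K$ has probability $\mathrm e^{-h|C|}$. Therefore
$$\mathbb E\big[1-\mathrm e^{-h|P^*|}\big]\le\mathbb E\big[(1-\mathrm e^{-h|C|})\mathrm e^{-h|C|}\big]=M_x(t,2h)-M_x,$$
$$h\,\mathbb E|P^*|\le\mathbb E\big[h|C|\mathrm e^{-h|C|}\big]\le M_x .$$

It remains to bound the boundary term. If $y\in P^*\cap\partial S^*$, there is a path $y,z,w$ in $H$ such that
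$$x\leftrightarrow y,\qquad x\notin K,\qquad z\notin K,\qquad w\in K.\tag{10}$$
Adding $yz$ to $\eta_t$ turns any outcome satisfying (10) into an outcome in
$$\mathcal P_{z,w}=\{x\leftrightarrow z,\ x\notin K,\ w\in K\}.$$
So, for fixed $y,z,w$, the event (10) has probability at most $\varepsilon^{-1}\mathbb P(\mathcal P_{z,w})$.

On $\mathcal P_{z,w}$, the edge $zw$ is closed and pivotal for $\{x\leftrightarrow\Gamma\}$. The events $\mathcal P_{z,w}$ and $\mathcal P_{w,z}$ are disjoint. Russo's formula for $\eta_t$, conditionally on $\omega$ and $\Gamma$, gives
$$\partial_tM_x=\sum_e\mathbb P(e\notin\omega,\ e\text{ is pivotal})\ge\sum_{(z,w)}\mathbb P(\mathcal P_{z,w}),$$
where the last sum runs over ordered pairs of neighbors. Hence $\mathbb E|P^*\cap\partial S^*|\le D\varepsilon^{-1}\partial_tM_x$.

Substituting these bounds into (9) yields
$$2M_x-M_x(t,2h)\le(D+1)MM_x+A_1\psi(M)\big(D\varepsilon^{-1}\partial_tM_x+M_x\big).$$
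Since $m/\psi(m)$ is bounded on $(0,1)$, this proves (2). ∎

### A.4 Proof of the Finite-Size Criterion (Theorem 2)

Both lemmas below concern a finite graph $H$ with degrees at most $D$. The first integrates (2) to obtain a tail smaller than $1/r$ at some scale $r$. The second turns such a tail into exponential decay.

#### A.4.1 Integrating the differential inequality

**Lemma 7.** There is $c=c(D,\varepsilon)>0$ with the following property. For every $n$ and $\zeta>0$ there is an integer $r=r(D,\varepsilon,n,\zeta)$ such that, under Assumption 3,
$$\max_x\mathbb P(|C_{3\varepsilon}(x)|\ge n)\le c\quad\Longrightarrow\quad\max_x\mathbb P(|C_\varepsilon(x)|\ge r)\le\zeta/r .$$

*Proof.* For $j\ge0$, put
$$L_j=L_0+j\log2,\qquad\rho_j=AL_j^{-1-a},\qquad w_j=L_j^{-1-a/2},\qquad u_j=\rho_j+2\mathrm e^{-w_j/\rho_j}.$$
Since $w_j/\rho_j=L_j^{a/2}/A$, we can choose $L_0=L_0(D,\varepsilon)$ so large that
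$$\rho_0\le1,\qquad\sum_jw_j\le\varepsilon,\qquad\prod_j(1+u_j)\le2 .$$
Set $c=\mathrm e^{-L_0}/4$ and $h_j=2^{-j}/\lceil n/c\rceil$. Let $t_0=3\varepsilon$ and $t_{j+1}=t_j-w_j$, so that $t_j\ge2\varepsilon$ for all $j$. We claim that $m_j=M(t_j,h_j)$ satisfies
$$m_j\le\tfrac12\mathrm e^{-L_j}\prod_{i<j}(1+u_i)\le\mathrm e^{-L_j}.\tag{11}$$

For $j=0$, the hypothesis gives $m_0\le c+nh_0\le2c$. Assume (11) for $j$. Fix $x$, and let $f(t)=M_x(t,h_{j+1})$ on $[t_{j+1},t_j]$. Since $M_x$ increases in both arguments, (2) gives
$$(2-\rho_j)f\le m_j+\rho_jf'.$$
Hence $\mathrm e^{-(2-\rho_j)t/\rho_j}\big(f(t)-m_j/(2-\rho_j)\big)$ is nondecreasing on this interval. Using $f(t_j)\le m_j$ and $\rho_j\le1$, we get
$$f(t_{j+1})\le m_j\Big(\frac1{2-\rho_j}+\mathrm e^{-w_j/\rho_j}\Big)\le\frac{m_j}2(1+u_j).$$
Taking the maximum over $x$ proves (11) for $j+1$.

Now integrate (2) at $h=h_j$ over $t\in[\varepsilon,2\varepsilon]$. Its left side increases with $t$, so
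$$\varepsilon\,\mathbb E\big[(1-\mathrm e^{-h_j|C_\varepsilon(x)|})^2\big]\le(1+\varepsilon)\rho_j\mathrm e^{-L_j}.$$
For the integer $r=1/h_j$, this gives
$$r\,\mathbb P(|C_\varepsilon(x)|\ge r)\le\frac{4\rho_j\mathrm e^{-L_j}}{\varepsilon h_j}=\frac{4\rho_j\mathrm e^{-L_0}}{\varepsilon h_0}.$$
The right side is at most $\zeta$ once $j$ is large enough. ∎

#### A.4.2 From a small tail to exponential decay

**Lemma 8.** Let $\sigma$ satisfy Assumption 3, and write $C(x)$ for its clusters. Put $\nu=(D+1)^2r$. If $p=\max_x\mathbb P(|C(x)|\ge r)\le\mathrm e^{-2}/\nu$, then
$$\mathbb P(|C(x)|\ge m)\le\mathrm e^{1-m/(2r\nu)}\quad\text{for all }x\text{ and }m .$$

*Proof.* We maintain a list of *seeds*, initially $(x)$, and a vertex set $U$, initially empty. Process the seeds in order. A seed $y$ *succeeds* if $y\notin\overline U$ and its cluster in $\sigma[V\setminus\overline U]$ has at least $r$ vertices. In that case, let $W$ be the first $r$ vertices found by a fixed breadth-first search from $y$ in that graph. Add $W$ to $U$, and append to the list, in a fixed order, the at most $\nu$ vertices within distance two of $W$. A failure changes nothing. Stop when the list is exhausted.

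Suppose there are fewer than $s$ successes. Every vertex of $C(x)$ outside the final set $\overline U$ is connected to a seed in $\sigma[V\setminus\overline U]$. To see this, follow an open path from $x$ after its last visit to $\overline U$, or from $x$ itself if there is no such visit. That seed lies outside $\overline U$, so it failed because its cluster had fewer than $r$ vertices. There are at most $s\nu$ seeds, and $|\overline U|\le s\nu$. Hence $|C(x)|\le2rs\nu$.

If there are at least $s$ successes, the first $s$ occur among the first $s\nu$ positions of the list. Fix these $s$ positions, and process only the seeds at those positions. Since failures change nothing, it suffices to bound the probability that all $s$ attempts succeed.

The sets found by the earlier attempts determine $U$ and the next seed. The event that these sets take given values depends only on edges meeting $U$. The next attempt depends only on edges not meeting $\overline U$. By Assumption 3, it succeeds with conditional probability at most $p$. Thus
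$$\mathbb P(|C(x)|>2rs\nu)\le\binom{s\nu}{s}p^s\le(\mathrm e\nu p)^s\le\mathrm e^{-s}.$$
Take $s=\lceil m/(2r\nu)\rceil-1$. The bound is trivial when $s=0$. ∎

#### A.4.3 Proof of the theorem

Take $H$ and $D$ from Proposition 1, and define $\varepsilon$ by $3\varepsilon=(\delta/(D+1)^2)^k$. Then $\varepsilon\le1/4$. Let $c$ be the constant of Lemma 7. By Proposition 1, the hypothesis of Theorem 2 implies the hypothesis of Lemma 7 on every finite induced subgraph of $H$.

On each such subgraph, apply Lemma 7 with $\zeta=\mathrm e^{-2}(D+1)^{-2}$, and then apply Lemma 8 to $\omega$ sprinkled with density $\varepsilon$. The resulting bound does not depend on the subgraph, and it also holds for the smaller configuration $\omega$. Letting the subgraphs increase to $H$ proves the theorem with $b=1/(2r\nu)$. ∎

### A.5 Proof of Sharpness (Theorem 3)

Each $\omega_s$ satisfies Assumption 1. Sprinkling it with density $\delta$ gives the law of $\omega_{s+\delta-s\delta}$, which is stochastically dominated by $\omega_{s+\delta}$.

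For (a), choose $\delta>0$ with $t+\delta<t_c$. All clusters of $\omega_{t+\delta}$ are finite, and there are finitely many orbits. Hence $\sup_x\mathbb P(|C_{t+\delta}(x)|\ge n)\to0$ as $n\to\infty$. Apply Theorem 2 to $\omega_t$.

For (b), let $\delta=(t-t_c)/2$. The model $\omega_{t-\delta}$ has an infinite cluster with positive probability, so the conclusion of Theorem 2 fails for it. Hence $\max_x\mathbb P(|C_t(x)|\ge n)>c(\Delta,k,\delta)$ for every $n$. Let $n\to\infty$, again using that there are finitely many orbits.

The last assertion is (a) at $t=0$ when $t_c>0$, and (b) when $t_c=0$. ∎

### A.6 Proof of the Applications (Corollary 1)

In each case we exhibit an invariant, finitely dependent bond percolation that has no infinite cluster after some sprinkling of positive density. Theorem 3 then gives exponential tails.

(a) Given $\mathcal F_e$ and the sprinkling on the other edges, the edge $e$ lies in $\omega^s\cup\eta_\delta$ with probability
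$$\mathbb P(\xi_e\le s\mid\mathcal F_e)+\delta\,\mathbb P(\xi_e>s\mid\mathcal F_e)\le\mathbb P(\xi_e\le s'\mid\mathcal F_e).$$
The event that the cluster of $x$ has at least $n$ vertices is increasing and depends on finitely many edges. Replace their states in $\omega^s\cup\eta_\delta$ by their states in $\omega^{s'}$, one edge at a time. No replacement lowers the probability of the event. Letting $n\to\infty$ shows that $\omega^s\cup\eta_\delta$ has no infinite cluster.

(b) Let $\omega$ consist of the edges with both endpoints open. Suppose that some site sprinkling of positive density does not percolate. Apply Lemma 1 with $I_f$ the set of endpoints of the edge $f$. This gives a bond sprinkling of positive density whose edges all have both endpoints sprinkled. Its union with $\omega$ has no infinite cluster.

(c) Tile $\mathbb R^d$ by cubes of side $1/j$, where $j>2\sqrt d$ is an integer. Points in the same cube or in touching cubes are then at distance less than one. Let $G$ join distinct cubes at distance at most one. Declare an edge open if its two cubes contain Cox points at distance less than one from each other. This percolation satisfies Assumptions 1 and 2, and the cubes occupied by any Cox component form one of its clusters.

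Choose $\lambda'>\lambda$ below the threshold. The process with intensity $\lambda'\Lambda$ can be coupled to contain the process with intensity $\lambda\Lambda$ together with an independent homogeneous Poisson process of positive intensity. The latter occupies the cubes independently. For each edge $f$ of $G$, let $I_f$ be a shortest sequence of touching cubes that joins its two ends and includes them. Lemma 1 gives a bond sprinkling of positive density in which the two cubes of each sprinkled edge are occupied and connected at intensity $\lambda'$. So the sprinkled model has no infinite cluster. Finally, the diameter of a Cox component is at most a constant times the number of cubes it occupies, and only finitely many cubes meet the unit cube. ∎
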